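\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\RR}{\mathbb{R}} \nc{\CC}{\mathbb{C}} \nc{\HH}{\mathbb{H}} \nc{\TT}{\mathbb{T}}
\nc{\ggo}{\mathfrak{g}} \nc{\kg}{\mathfrak{k}} \nc{\ngo}{\mathfrak{n}}
\nc{\bca}{\mathcal{B}} \nc{\lca}{\mathcal{L}} \nc{\nca}{\mathcal{N}}
\nc{\jca}{\mathcal{J}} \nc{\zca}{\mathcal{Z}}
\nc{\vp}{\varphi} \nc{\ve}{\varepsilon} \nc{\vt}{\vartheta} \nc{\wt}{\widetilde}
\nc{\ddb}{i\partial\bar\partial} \nc{\la}{\langle} \nc{\ra}{\rangle}
\nc{\tr}{\operatorname{tr}} \nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}}
\nc{\osc}{\operatorname{osc}} \nc{\Rm}{\operatorname{Rm}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
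\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[Chern-Ricci flow of non-invariant metrics]{On the Chern-Ricci flow of non-invariant metrics on solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the long-time behavior of the Chern-Ricci flow starting at an arbitrary hermitian metric on a compact quotient of a Lie group whose Chern-Ricci form is nonpositive and has an abelian ideal as its kernel. Every solution is smoothly asymptotic to a straight line. We identify the slope, decide when the normalized curvature is bounded, find its exact growth rate otherwise, and characterize convergence to an expanding soliton under the natural dilations of the universal cover. This settles two conjectures of Tosatti and Weinkove on Inoue surfaces and elliptic bundles. The normalized flow always converges smoothly, but the limit need not be the expected one if the metric is not Gauduchon, and the curvature is unbounded for a generic Gauduchon metric.
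\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

A family $\omega(t)$ of hermitian metrics on a complex manifold $M$ of dimension $n$ solves the {\it Chern-Ricci flow} (CRF) if
\begin{equation}\label{CRF}
\frac{\partial}{\partial t}\omega=-p(\omega), \qquad\mbox{where}\qquad p(\omega)=-\ddb\log\omega^n
\end{equation}
is the Chern-Ricci form (see \cite{Gll,TW2,TW3}; time runs twice as fast in \cite{LR}). We are interested in compact quotients $M=\Gamma\backslash G$ of a simply connected Lie group with a left-invariant complex structure $J$. All left-invariant hermitian metrics have the same Chern-Ricci form, say $-\alpha$, so the invariant solutions are the straight lines $\omega_0+t\alpha$. Assume that
\begin{equation}\label{hyp}
0\ne\alpha\geq 0 \qquad\mbox{and}\qquad \kg:=\operatorname{Ker}\alpha \ \mbox{ is an abelian ideal of }\ \ggo=\operatorname{Lie}(G).
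\end{equation}
Lauret and Rodr\'iguez Valencia proved in \cite[Section 5]{LR} that for left-invariant $\omega_0$, the metrics $\omega(t)/t$ on $G$ then converge in the pointed sense to an expanding Chern-Ricci soliton (see also \cite{L2,FV}). Our aim is to remove the invariance assumption on $\omega_0$.

Non-invariant solutions have been studied when $\dim_\CC\kg=1$. On Inoue surfaces, $\omega(t)/t\to\alpha$ uniformly after an initial conformal change \cite{FTWZ}, and an analogous result holds on a family of Oeljeklaus-Toma manifolds \cite{Z}. Angella and Tosatti \cite{AT} obtained uniform convergence for all Gauduchon metrics on Inoue surfaces, and smooth convergence with bounded curvature in the $\partial\bar\partial$-class of the Tricerri-Vaisman metric. The picture for elliptic bundles is similar \cite{TWY,AT}. These are the strongest results we know of (see \cite{AC} for a recent account). Tosatti and Weinkove conjectured that $\omega(t)/t\to\alpha$ smoothly and with bounded curvature, for every hermitian metric on an Inoue surface and every Gauduchon metric on an elliptic bundle over a curve of genus at least two \cite[Conjectures 4.5 and 4.2]{TW3}.

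In Section \ref{chern}, we show that \eqref{hyp} forces $G$ to be solvable, and that the leaves of $\kg$ fill the fibers of a submersion of $M$ onto a torus $\bca$ at a polynomial rate. Section \ref{leaf} contains the main analytic step: every hermitian metric becomes Chern-Ricci flat along the leaves after adding $\ddb u$, for a function $u$ which is smooth on all of $M$. The flow is studied in Sections \ref{flow}, \ref{conv} and \ref{sol}. Assuming only \eqref{hyp}, we prove the following for {\it every} hermitian metric $\omega_0$ on $M$:

\begin{itemize}
\item There are smooth $(1,1)$-forms $\omega_\infty$, $\chi$ and $\gamma>0$ such that
$$
\omega(t)=t\,\omega_\infty+\chi+O(t^{-\gamma}) \qquad\mbox{in } C^s(M), \mbox{ for all } s.
$$
The form $\omega_\infty$ solves a Monge-Amp\`ere equation on $\bca$ which depends on $\omega_0$, and $(M,\omega(t)/t)$ collapses to $\bca$ (Theorem \ref{main}).

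\item The Chern curvature of $\omega(t)/t$ is bounded, grows like $t^{1/2}$ or grows like $t$. Which case occurs can be read off from $d\omega_0$ (Theorem \ref{curv}).

\item After dilating the leaves by biholomorphisms of $G$, $\omega(t)/t$ converges locally uniformly if and only if $\omega_0$ is K\"ahler along the leaves. The limit is an expanding soliton. The convergence is smooth if and only if the coefficients of $d\omega_0$ in a left-invariant frame are constant along the leaves (Theorem \ref{soliton}).
\end{itemize}

The last item contains the result from \cite{LR} quoted above. We keep hypothesis \eqref{hyp} throughout our treatment of Lie groups, and we do not consider finite-time singularities.

Finally, Section \ref{4dim} gives applications to almost-abelian solvmanifolds, Oeljeklaus-Toma manifolds of any type and complex surfaces. In the two conjectures, smooth convergence turns out to be true, the curvature bound is false, and on an Inoue surface the limit may differ from $\alpha$.

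\section{Chern-Ricci form}\label{chern}

We first isolate the properties of the foliation $\operatorname{Ker}\alpha$ which will be used. Let $\CC^k$ act smoothly on a compact connected manifold $M$ by $(x,\zeta)\mapsto x\zeta$, and let $\kg$ be the space of fundamental vector fields. A function is {\it basic} if it is constant on the orbits, and a vector field $X$ is {\it adapted} if $[X,\kg]\subset\kg$. We write $B_R\subset\CC^k$ for the ball of radius $R$ and $\|\cdot\|_s$ for the $C^s(M)$ norm.

\begin{definition}
A compact connected complex manifold $M$ of dimension $n=k+m$, $k,m\geq 1$, with such an action is {\it admissible} if:
\begin{itemize}
\item[(A1)] The action preserves a volume form, and finitely many adapted fields span $TM$.
\item[(A2)] There are a surjective submersion $\pi:M\to\bca$, constant on the orbits, and $C,\theta_0>0$ such that $xB_R$ is $CR^{-\theta_0}$-dense in the fiber through $x$, for all $x$ and $R\geq 1$.
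\item[(A3)] $M$ is covered by local biholomorphisms $\CC^k\times\{|w|<1\}\to M$ of the form $(z,w)\mapsto x(w)\,(\Theta(w)z)$, with $\Theta(w)\in\mathrm{GL}_k(\CC)$ smooth in $w\in\CC^m$.
\item[(A4)] There is a closed $(1,1)$-form $\alpha\geq0$, whose kernel is the tangent space to the orbits, such that $\ddb\log\Omega=\alpha$ for $\Omega:=\binom nk\alpha^m\wedge\omega_*^k$. Here $\omega_*$ is any hermitian metric restricting to $i\sum d\zeta_a\wedge d\bar\zeta_a$ on the orbits.
\end{itemize}
\end{definition}

In the charts (A3), the condition $[X,\kg]\subset\kg$ implies that an adapted field has the form
\begin{equation}\label{X}
X=\operatorname{Re}\big(\xi(w)\cdot\partial_w+\ell(z,w)\cdot\partial_z\big), \qquad \ell \mbox{ real-affine in } z.
\end{equation}

\begin{example}\label{bundle}
A holomorphic principal torus bundle over a compact manifold $\bca$ with ample canonical bundle is admissible. Here $\alpha$ is the K\"ahler-Einstein form of $\bca$, and the horizontal lifts for a principal connection are adapted.
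\end{example}

\begin{proposition}\label{struct}
Let $M=\Gamma\backslash G$ satisfy \eqref{hyp}, and put $K=\exp\kg$. Then $G$ is solvable, $S=G/K$ is biholomorphic to a homogeneous bounded domain, and $M$ is admissible for the right action of $K$. The base is the torus $\bca=\Gamma N\backslash G$, where $N$ is the nilradical.
\end{proposition}

\begin{proof}
By the formula for $p$ in \cite[Section 2]{LR}, $\alpha=d\beta$, where $\beta(X)$ is a constant multiple of $\tr(J\ad X)-\tr\ad JX$. So $\kg\neq0$, as $M$ is compact. For $X\in\kg$ both maps have square zero, hence $\beta|_\kg=0$. Thus $\alpha$ descends to a left-invariant K\"ahler form on $S$ with a bounded primitive. By \cite{DN}, a homogeneous K\"ahler manifold is a holomorphic bundle over a homogeneous bounded domain whose fiber, with the induced metric, is the product of a flat manifold and a compact one. A bounded primitive excludes both compact factors and large flat discs, by Stokes' theorem. Hence $S$ is a homogeneous bounded domain.

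Such a domain is contractible, and its connected automorphism group is linear \cite{Kn}. A nontrivial linear semisimple group is not contractible, so $S$ and $G$ are solvable. The Bergman metric makes $S$ an Einstein solvmanifold of negative scalar curvature. By \cite{L1} and \cite[Section 4]{Hbr}, the Lie algebra of such a group has an element whose eigenvalues on the nilradical all have positive real part.

By Mostow's theorem \cite[Chapter III]{R}, $\Gamma\cap N$ is cocompact in $N$ and $\Gamma N/N$ is a lattice in the vector group $G/N$. The logarithms of the moduli of the weights of $G$ on $\ngo/\kg$ are linear forms on $G/N$, and we have just seen that they are all negative on a nonempty open cone. So some $\gamma\in\Gamma$ contracts $\ngo/\kg$. Write $N=(\Gamma\cap N)D$ with $D$ compact. Then $N=(\Gamma\cap N)\gamma^jD\gamma^{-j}$ for all $j$. By the Campbell-Hausdorff formula, each element of $\gamma^jD\gamma^{-j}$ equals $\exp\zeta\exp X$, with $\zeta\in\kg$, $|\zeta|\leq Ce^{Cj}$ and $|X|\leq Ce^{-j/C}$. These bounds survive conjugation by a compact subset of $G$, which gives (A2).

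Left-invariant fields are adapted and $G$ is unimodular, so (A1) and (A4) hold. Let $Z_a$ be a complex basis of $\kg$. The corresponding right-invariant fields are holomorphic, and they generate the holomorphic action $(g,z)\mapsto g\exp(\sum z_a\Ad(g^{-1})Z_a)$. Applying it to a holomorphic transversal and translating, we obtain (A3).
\end{proof}

Each fiber $Y$ of $\pi$ inherits an invariant smooth probability measure $\mu$. Let $\bar f$ denote the fiberwise average of $f$. We write $\nabla f$, $\nabla^2f$, $f''=(f_{a\bar b})$ and $\Delta f=\tr f''$ for derivatives in $\zeta$, and convolutions are also taken in $\zeta$.

\begin{lemma}\label{heat}
Assume (A1) and (A2). There is $\theta>0$ such that for any constant hermitian matrix $a>0$, the heat semigroup $H_t$ of $f\mapsto\tr(af'')$ satisfies
\begin{equation}\label{equi}
\|H_tf-\bar f\|_0\leq Ct^{-\theta}\|f\|_1, \qquad t\geq1.
\end{equation}
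In particular, the action on each fiber is uniquely ergodic. The equation $\Delta v=f-\bar f$ has a smooth solution for every smooth $f$, and for each $s$ there is $s'$ such that
\begin{equation}\label{dioph}
\|v-\bar v\|_s\leq C\|\Delta v\|_{s'}, \qquad\forall v\in C^\infty(M).
\end{equation}
\end{lemma}

\begin{proof}
If $X$ is adapted, then $X(f(\cdot\,\zeta))=(Xf+D\zeta\cdot\nabla f)(\cdot\,\zeta)$ for a constant real-linear map $D$. Integrating by parts, we see that the commutator of $X$ with convolution by a Schwartz kernel at scale $\sqrt t$ is again such a convolution. Hence $\|H_tf\|_s\leq C_s\|f\|_s$. Since $|\nabla H_tf|\leq Ct^{-1/2}\|f\|_0$, (A2) gives $\osc_YH_tf\leq C(Rt^{-1/2}+R^{-\theta_0})\|f\|_1$. Taking $R=t^{1/4}$ proves \eqref{equi}.

If $\bar f=0$, interpolation gives $\|H_tf\|_s\leq Ct^{-\theta/2}\|f\|_{2s}$ for $s\geq 1$. By the semigroup property, $\|H_tf\|_s\leq Ct^{-2}\|f\|_{s'}$ for some $s'$. So $-\int_0^\infty H_t\,dt$ inverts $\Delta$ on smooth functions of average zero.
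\end{proof}

\section{Leafwise Chern-Ricci flat metrics}\label{leaf}

Only (A1) and (A2) are assumed in this section, so $M$ need not be complex.

\begin{theorem}\label{CY}
Let $\eta$ be a smooth map from $M$ to the positive hermitian $k\times k$ matrices. There exist $u\in C^\infty(M)$ and a smooth basic function $c$ such that
$$
\eta_\infty:=\eta+u''>0, \qquad \det\eta_\infty=e^c.
$$
On each fiber, $c$ is unique and $u$ is unique up to a constant.
\end{theorem}

Uniqueness follows from the strong maximum principle, since the orbits are dense in the fibers.

\begin{remark}\label{kahler}
If $\eta$ is K\"ahler along the orbits, which is automatic for $k=1$, then $\eta_\infty=\bar\eta$. Indeed, solve $\Delta u=\tr(\bar\eta-\eta)$ and put $\beta=\eta+u''-\bar\eta$. Then $\Delta\beta=(\tr\beta)''=0$, so $\beta=0$ by \eqref{dioph}. On Inoue surfaces this linear equation was solved in \cite{AT}. Conversely, if $\eta_\infty$ is basic, then $\eta$ is K\"ahler along the orbits. For compact orbits, Theorem \ref{CY} reduces to \cite{TW1}.
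\end{remark}

\begin{corollary}\label{lin}
For every $h\in C^\infty(M)$ there is $v\in C^\infty(M)$ such that $\la h\ra:=h+\tr(\eta_\infty^{-1}v'')$ is basic. The map $h\mapsto\la h\ra$ is well defined and linear, and $\min_Yh\leq\la h\ra\leq\max_Yh$ on each fiber $Y$.
\end{corollary}

\begin{proof}
Apply the theorem to $e^{h\sin(s)/k}\eta_\infty$ on $M\times S^1$. At $s=0$ the solution is basic by uniqueness, and we take for $v$ its $s$-derivative there. The rest is the maximum principle.
\end{proof}

We prove Theorem \ref{CY} by homogenization. We use perturbed test functions \cite{Ev}, invariant measures \cite{PV}, and compactness iterations in the manner of \cite{AL,Sv}; see \cite{AGK} for bounded correctors of linear almost periodic equations. The main difficulty is that the equation is not known in advance to be uniformly elliptic.

\subsection*{The penalized equation}
Fix $\ve_0>0$ with $\eta\geq5\ve_0I$. For a constant hermitian matrix $A$, put
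$$
F_A[u]=\log\det(\eta+A+u''),
$$
with the value $-\infty$ where the matrix is not positive. {\it On the orbit of $x$}, we identify $u$ with the function $\zeta\mapsto u(x\zeta)$ on $\CC^k$.

\begin{lemma}\label{pen}
For $0<\delta\leq1$, $|A|\leq2\ve_0$ and $h\in C^\infty(M)$, the equation $F_A[u]=\delta u+h$ has a unique smooth solution, which depends smoothly on $(\delta,A)$. For $h=0$, the following hold uniformly in $\delta$ and $A$.
\begin{itemize}
\item[(i)] $\|\delta u\|_0\leq C$ and $\|u\|_1\leq C\delta^{-k-1}$.
\item[(ii)] If $\rho\in C^2(\CC^k)$ satisfies $\rho''\geq-\ve_0I$ and $\rho\leq u$ on an orbit, then $\Delta u\leq C(1+u-\rho)$ there.
\end{itemize}
\end{lemma}

\begin{proof}
The maximum principle bounds $\delta u$, and hence $\log\det g$, where $g=\eta+A+u''$. Let $Lv=\tr(g^{-1}v'')$. For a unit $Z\in\kg$, concavity gives $L(ZZu)\geq\delta ZZu-C\tr g^{-1}$. If $\rho''\geq-2\ve_0I$, then $L(u-\rho)\leq k-\ve_0\tr g^{-1}$. So for a large constant $\Lambda$,
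\begin{equation}\label{C2}
L\big(ZZu-\Lambda(u-\rho)\big)\geq\delta ZZu+\tr g^{-1}-\Lambda k,
\end{equation}
and the same holds with $\Delta u$ in place of $ZZu$. Taking $\rho=0$ we get $ZZu\leq C/\delta$. As $\Delta u\geq-C$, it follows that $|\nabla^2u|\leq C/\delta$ and $\tr g^{-1}\leq C\delta^{1-k}$. For adapted $X$, we have $|(L-\delta)Xu|\leq C(1+|\nabla^2u|)\tr g^{-1}$, which gives (i).

For (ii), replace $\rho$ by $\rho-\ve|\zeta|^2$, so that $\Delta u-\Lambda(u-\rho)$ attains its maximum. At that point $\tr g^{-1}\leq C$ by \eqref{C2}, hence $\Delta u\leq C$. Now let $\ve\to0$.

For existence, deform $h$ linearly from $F_A[0]$. The Hessian bound holds along this path, so the Evans-Krylov and Schauder estimates bound $u$ in $C^{2,1/2}(\CC^k)$ on every orbit. The map $L-\delta:C^{2,1/2}(\CC^k)\to C^{1/2}(\CC^k)$ has a uniformly bounded inverse. The implicit function theorem therefore continues the solution by a fixed step on every orbit. These solutions are unique, so they define a function $u$ on $M$.

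To see that $u$ is smooth, let $\Phi_y$ be the composition of the flows of the spanning adapted fields, for times $y=(y_i)$. Then $\Phi_y(x\zeta)=\Phi_y(x)(Q_y\zeta)$ with $Q_y$ real-linear. So $u(\Phi_y(x\,\cdot))$ solves an equation in $C^{2,1/2}(\CC^k)$ depending smoothly on $(y,\delta,A)$. The implicit function theorem applies again, and $y\mapsto\Phi_y(x)$ is a submersion at $0$.
\end{proof}

We denote the solution for $h=0$ by $u^A_\delta$, and put $f^A_\delta=\delta u^A_\delta$ and $g^A_\delta=\eta+A+(u^A_\delta)''$. The index $A$ will often be omitted. Looking at the extrema of $u_\delta-v$ on a fiber $Y$, we obtain
\begin{equation}\label{comp}
\min_YF_A[v]-\delta\osc_Yv\leq f^A_\delta\leq\max_YF_A[v]+\delta\osc_Yv \qquad\mbox{on } Y.
\end{equation}
Bounded plurisubharmonic functions on $\CC^k$ are constant. By compactness in $C^1_{loc}$, if $R_j\to\infty$ and $r<1$, then
\begin{equation}\label{liou}
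|v_j|+|\Delta v_j|\leq C,\ \ v_j''\geq-o(1)\ \mbox{ on } B_{R_j} \quad\Longrightarrow\quad \sup_{B_{rR_j}}|\nabla v_j|\to0.
\end{equation}

\begin{lemma}\label{contact}
Fix a fiber $Y$ and $|A|\leq2\ve_0$.
\begin{itemize}
\item[(i)] For every smooth $h>0$ there is a smooth $v$ with $I+v''>0$ and $h\leq C\|h\|_{L^{2k}(\mu)}\det(I+v'')^{1/k}$ on $Y$, where $C=C(k)$.
\item[(ii)] Given $\delta_j\to0$, there is an invariant Borel $\mu$-null set $\zca\subset Y$ with the following property. On each orbit in $Y\smallsetminus\zca$, a subsequence of $g_{\delta_j}$ converges locally smoothly to a positive matrix function.
\end{itemize}
\end{lemma}

\begin{proof}
We use the Alexandrov argument, as in \cite{Bl}. Let $v$ be smooth and bounded on $\CC^k$, and let $E$ be the set of points minimizing $v+\ve|\cdot-y|^2$ for some $y\in B_R$. The map $\zeta+\nabla v/2\ve$ sends $E$ onto $B_R$ and has nonnegative differential on $E$. Comparing real and complex determinants, we obtain
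\begin{equation}\label{abp}
R^{2k}\leq C\int_E\det(I+v''/\ve)^2.
\end{equation}

(i) By unique ergodicity, choose $R$ so that the average of $h^{2k}$ over $B_{2R}$ is at most $2\int h^{2k}d\mu$ on the orbit of every point of $Y$. Solve $\det(I+v'')=e^{\delta v}h^k$ with $\delta=R^{-2}$. Apply \eqref{abp} with $\ve=1$ on the orbit of a minimum point of $v|_Y$. Then $E\subset B_{2R}$ and $\delta v\leq\delta\min_Yv+1$ on $E$. Hence $1\leq Ce^{2\delta\min_Y v}\int h^{2k}d\mu$, as required.

(ii) Let $E_\delta$ be the set of $x\in Y$ such that $\rho(\zeta)=u_\delta(x)+\nabla u_\delta(x)\cdot\zeta-\ve_0|\zeta|^2$ lies below $u_\delta$ on the orbit of $x$. On $E_\delta$ we have $0\leq\ve_0I+u_\delta''\leq g_\delta$. Apply \eqref{abp} with $\ve=\ve_0$, noting that $E\subset B_{R+C(\delta)}$. Averaging over $Y$ and letting $R\to\infty$ gives $\mu(E_\delta)\geq1/C$. So $\limsup E_{\delta_j}$ has positive measure. Let $\zca$ be the union of the orbits which meet it in a Lebesgue null set. By ergodicity, $\mu(\zca)=0$.

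If $x\in E_\delta$, then $v=1+u_\delta-\rho\geq1$ satisfies $v(0)=1$ and $|\Delta v|\leq Cv$, by Lemma \ref{pen}. By the Harnack inequality, $v$ and $\Delta v$ are locally bounded independently of $\delta$. For the complex Monge-Amp\`ere equation, local bounds on the solution and its Laplacian give interior $C^{2,\gamma}$ bounds \cite[Theorem 1.2]{TWWY}. The Schauder estimates finish the proof.
\end{proof}

\subsection*{The effective equation}

\begin{proposition}\label{eff}
As $\delta\to0$, $f^A_\delta(x)$ converges locally uniformly on $M\times\{|A|<2\ve_0\}$ to a function $c(x,A)$, which is basic in $x$, and concave and differentiable in $A$. Its gradient $\bar a(x,A)$ in $A$ is continuous and positive definite.
\end{proposition}

\begin{proof}
Fix a fiber $Y$ and define the concave function $c(A)=\sup_v\min_YF_A[v]$, where $v$ is smooth. We work at a given $A$, which we absorb into $\eta$, and write $c=c(0)$. By \eqref{comp}, $\min_Yf_\delta\to c$.

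{\it Step 1: duality.} Let $\bar a$ be a supergradient of $c(\cdot)$ at $0$. Consider pairs $(Q,h)$ of a continuous hermitian matrix function and a continuous function on $Y$. The open convex set $\{\log\det(\eta+Q)>c+h\}$ misses the subspace of all pairs $(A+v'',\tr(\bar aA))$. The Hahn-Banach theorem gives a matrix-valued measure $\sigma\geq0$ and a measure $\nu\geq0$, not both zero, with
\begin{equation}\label{closed}
\int\tr(v''d\sigma)=0 \quad\forall v\in C^\infty(Y), \qquad \sigma(Y)=\nu(Y)\,\bar a.
\end{equation}
We may thus take $\nu(Y)=1$. The separation inequality says that for all continuous $g>0$,
$$
\jca(g):=\int\tr(g\,d\sigma)-\int\log\det g\,d\nu\geq\int\tr(\eta\,d\sigma)-c.
$$
On the other hand, $\jca(g_\delta)=\int\tr(\eta\,d\sigma)-\int f_\delta\,d\nu$. Hence $f_\delta\to c$ in $L^1(\nu)$ and $\jca(g_\delta)\to\inf\jca$.

Write $\sigma=a\nu+\sigma^s$, with $\sigma^s$ singular with respect to $\nu$. By approximation, we may test $\jca$ on the function equal to $(a+\ve I)^{-1}+\ve I$ $\nu$-a.e.\ and to $\ve I$ $\sigma^s$-a.e. This gives $\inf\jca\leq\int(k+\log\det a)\,d\nu$. So $a>0$ $\nu$-a.e., and
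\begin{equation}\label{slack}
\int\big(\tr(ag_\delta)-k-\log\det(ag_\delta)\big)\,d\nu+\int\tr(g_\delta\,d\sigma^s)\longrightarrow0.
\end{equation}
Both integrands are nonnegative. Therefore $g_\delta\to a^{-1}$ in $\nu$-measure, and $\det a=e^{-c}$. For $h,v$ as in Lemma \ref{contact}, (i), the arithmetic-geometric mean inequality gives
$$
\int h\,d\nu\leq C\|h\|_{L^{2k}(\mu)}\int\tr((I+v'')d\sigma)=C\|h\|_{L^{2k}(\mu)}\tr\bar a.
$$
Thus $\nu$ has a density with respect to $\mu$, also denoted by $\nu$.

{\it Step 2: convergence.} We have $\nabla f_\delta\to0$, by Lemma \ref{pen}, (ii) with $\rho$ constant and \eqref{liou}. So any weak-$*$ limit of $f_\delta$ in $L^\infty(\mu)$ is invariant, hence constant. Integrating against $\nu$ shows that the constant is $c$. Since $f_\delta$ is bounded and $f_\delta\geq c-o(1)$, it follows that $f_\delta\to c$ in $L^{2k}(\mu)$.

For small $\delta$, choose a smooth $h>0$ with $h\geq e^{f_\delta/k}-e^{c/k}$ on $Y$ and small $L^{2k}$ norm. By Lemma \ref{contact}, $h\leq\beta\det(I+v'')^{1/k}$ with $\beta$ small. Put $\lambda=\beta/\ve_0$. At a maximum point of $u_{\delta'}-(1+\lambda)u_\delta+\beta v$ on $Y$, we have $g_{\delta'}+\beta(I+v'')\leq(1+\lambda)g_\delta$. Minkowski's inequality gives there
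$$
e^{f_{\delta'}/k}\leq(1+\lambda)e^{f_\delta/k}-h\leq e^{c/k}+C\lambda.
$$
At that point $f_{\delta'}\geq\max_Yf_{\delta'}-o(1)$ as $\delta'\to0$. Hence $f_\delta\to c$ uniformly on $Y$.

An inequality $|f_\delta-c|<\ve$ for one $\delta$ persists for nearby $Y$ and $A$. By \eqref{comp} with $v=u^A_\delta$, it then holds nearby, with $2\ve$, for all small $\delta'$. So the convergence is locally uniform in $(x,A)$.

{\it Step 3: $\sigma^s=0$.} By \eqref{slack}, choose $\delta_j\to0$ so that $g_{\delta_j}\to a^{-1}$ $\nu$-a.e.\ and the least eigenvalue of $g_{\delta_j}$ tends to zero $\sigma^s$-a.e. With $\zca$ as in Lemma \ref{contact}, (ii), it follows that $\sigma^s=1_\zca\sigma$. For $\varrho\in C_c^\infty(\CC^k)$, the map $w\mapsto\int\tr((\varrho''*w)d\sigma)$ is given by a measure which vanishes on smooth functions. So \eqref{closed} holds for $v=\varrho*w$, with $w$ any bounded Borel function. Take $w=1_\zca u_\delta$ and let $\varrho$ tend to the Dirac mass. We get $\int\tr(\eta\,d\sigma^s)=\int\tr(g_\delta\,d\sigma^s)\to0$, so $\sigma^s=0$.

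{\it Step 4: differentiability.} Let $(\nu_i,a_i)$, $i=1,2$, come from two supergradients $\bar a_i$, and use one sequence $\delta_j$ for both. On almost every orbit there is a smooth $g>0$ with $\nu_ia_i=\nu_ig^{-1}$ a.e., and \eqref{closed} gives $\partial_a\partial_{\bar b}(\nu_ig^{a\bar b})=0$ weakly. Thus $\nu_i$ is smooth on the orbit, and either positive or identically zero. By ergodicity $\nu_i>0$ a.e., so $a_1=a_2$. A direct computation gives
$$
\partial_a\partial_{\bar b}\big(\sqrt{\nu_1\nu_2}\,g^{a\bar b}\big)=-\tfrac14\sqrt{\nu_1\nu_2}\,\big|\partial\log(\nu_1/\nu_2)\big|_g^2.
$$
Integrate against a fixed bump function on the orbit of $x$, and then over $x\in Y$. The left-hand side gives zero, since $\sqrt{\nu_1\nu_2}\,a_1\in L^1(\mu)$ and $\mu$ is invariant. So $\nu_1/\nu_2$ is invariant, hence equal to $1$. Therefore $\bar a_1=\bar a_2=\int a_1d\nu_1>0$. Finally, $\bar a$ is continuous because gradients of concave functions converge when the functions converge to a differentiable one.
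\end{proof}

\subsection*{Comparison at large scales}
We will need barriers with bounded Hessian and rapidly oscillating Laplacian. The next lemma replaces the missing $L^\infty$ Calder\'on-Zygmund estimate.

\begin{lemma}\label{trunc}
Let $\bar Lv=\tr(\bar av'')$, with $\bar a>0$ constant, on a flat complex torus $\TT$. For every $\kappa>0$ there is $\Lambda$ such that, for any $\psi\in C^2(\TT)$ with $|\bar L\psi|\leq1$, some $\phi\in C^2(\TT)$ satisfies
$$
|\phi-\psi|\leq\kappa, \qquad |\nabla^2\phi|\leq\Lambda, \qquad \bar L\phi\geq\bar L\psi-\kappa.
$$
\end{lemma}

\begin{proof}
As $|\nabla\psi|\leq C$, we may subtract a mollification of $\psi$ at a fixed scale and assume that $|\psi|\leq\kappa/2$ and $|\bar L\psi|\leq2$. We look for $\phi$ with $|\phi|\leq\kappa/2$. If there is none, separation from the cone of positive functions gives a probability measure $\nu$ with $\int\bar L\phi\,d\nu\leq\int\bar L\psi\,d\nu-\kappa$ whenever $|\phi|\leq\kappa/2$ and $|\nabla^2\phi|\leq\Lambda$. By the Hahn-Banach theorem and mollification, we obtain a smooth probability density $\nu$ and smooth $\beta,\Sigma$ with
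$$
\bar L\nu=\beta+\partial_i\partial_j\Sigma^{ij}, \qquad \tfrac\kappa2\|\beta\|_{L^1}+\Lambda\|\Sigma\|_{L^1}\leq\int\nu\bar L\psi-\tfrac\kappa2\leq2.
$$
Here Haar measure has mass one. Let $\nu_0=1+\bar L^{-1}\beta$. Then $\int\nu_0\bar L\psi=\int\beta\psi\leq\frac\kappa2\|\beta\|_{L^1}$, so $\|\nu-\nu_0\|_{L^1}\geq\kappa/4$.

Suppose this happens for a sequence $\Lambda\to\infty$. The functions $\nu_0$ stay in a compact subset of $L^1$. Also $\nu-\nu_0\to0$ in measure, by the weak $(1,1)$ estimate for $\bar L^{-1}\partial_i\partial_j$. Since $(\nu-\nu_0)_-\leq|\nu_0|$ is uniformly integrable, it tends to zero in $L^1$. As $\int(\nu-\nu_0)=0$, we get $\|\nu-\nu_0\|_{L^1}\to0$, a contradiction.
\end{proof}

Consider sequences $x_j\to x$, $A_j\to A$ with $|A_j|\leq\ve_0$, $R_j\to\infty$ and $0\leq s_j\to0$. On the orbit of $x_j$, let $U_j$ be smooth functions such that, uniformly on $B_{R_j}$,
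\begin{equation}\label{back}
U_j=o(R_j^2), \qquad F_{A_j}[U_j]\to c(x,A).
\end{equation}
For a function $v$ on $B_1$, put $v^j=R_j^2v(\cdot/R_j)$ and
$$
\nca_j[v]=\frac{F_{A_j}[U_j+s_jv^j]-F_{A_j}[U_j]}{s_j}(R_j\,\cdot), \qquad \bar Lv=\tr(\bar a(x,A)v'').
$$
For $s_j=0$ the quotient means the derivative. Note that $\nca_j[v]$ is nondecreasing in $v''$.

\begin{lemma}\label{hom}
In this situation, the following hold.
\begin{itemize}
\item[(i)] Let $\psi_j\in C^2(B_1)$, with $\psi_j$ and $\bar L\psi_j$ bounded, and let $\bar L\psi_j$ have Lipschitz constant $o(R_j)$ on compact sets. On any smaller ball there are $\psi_j^\pm=\psi_j+o(1)$ with
$$
\nca_j[\psi_j^-]\geq\bar L\psi_j-o(1), \qquad \nca_j[\psi_j^+]\leq\bar L\psi_j+o(1).
$$
\item[(ii)] Let $V_j$ be smooth and uniformly bounded on $B_1$, with $\nca_j[V_j]=c_j+o(1)$ for some constants $c_j$. Assume that on compact sets, either $V_j$ is equicontinuous or $\nabla V_j=o(R_j)$. Then a subsequence converges locally uniformly to a function $V$ with $\bar LV=\lim c_j\in\RR$.
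\end{itemize}
\end{lemma}

\begin{proof}
(i) It suffices to obtain errors $C\kappa$ for each fixed $\kappa$ and large $j$. Cut off $\psi_j$, apply Lemma \ref{trunc}, rescale by $R_j$ and mollify at a large fixed scale $r$. On the rescaled smaller ball, this gives $\phi_j$ with
$$
|\phi_j-\psi_j^j|\leq2\kappa R_j^2, \quad \bar L\phi_j\geq\bar L\psi_j^j-2\kappa, \quad |\nabla^2\phi_j|\leq\Lambda, \quad |\nabla^3\phi_j|+|\nabla^4\phi_j|\leq C\Lambda/r.
$$
Let $Q_i$ be the vertices of a simplex containing all hermitian matrices of norm at most $\Lambda$, and let $\lambda_i$ be its barycentric coordinates. By Proposition \ref{eff}, we can fix $\tau>0$ and then $\delta$ so that $w_i=u_\delta^{A+\tau Q_i}$ satisfies
$$
F_{A_j+\tau Q_i}[w_i]\geq c(x,A)+\tau\big(\tr(\bar a(x,A)Q_i)-\kappa\big)
$$
on the fiber of $x_j$, for large $j$. For $\Phi_j=\tau\phi_j+\sum\lambda_i(\phi_j'')w_i$, we have
$$
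\Phi_j''=\sum\lambda_i(\phi_j'')(\tau Q_i+w_i'')+O(1/r).
$$
If $r$ is large, concavity gives $F_{A_j}[\Phi_j]\geq c(x,A)+\tau(\bar L\phi_j-2\kappa)$. Define $\psi_j^-$ by $U_j+\tau(\psi_j^-)^j=\Phi_j$. The function $s\mapsto F_{A_j}[U_j+sv^j]$ is concave and $s_j\leq\tau$, so \eqref{back} yields $\nca_j[\psi_j^-]\geq\bar L\psi_j-5\kappa$. Concavity also gives $\nca_j[-v]\leq-\nca_j[v]$, so we can take $\psi_j^+=-(-\psi_j)^-$.

(ii) Comparison with $(\pm C|\zeta|^2)^\pm$ shows that $c_j$ is bounded. By (i), any locally uniform limit is a viscosity solution of $\bar LV=\lim c_j$. It remains to prove compactness when $\nabla V_j=o(R_j)$.

For $\lambda>0$, solve $\bar L\psi_j=\lambda(\psi_j-V_j)$ on $B_1$ with zero boundary values. Then $|\psi_j|\leq\sup|V_j|$, and $\psi_j$ is bounded in $C^1$ for fixed $\lambda$. Let $y_j$ lie in a compact subset of $B_1$. For $\Lambda$ large, independent of $\lambda$, the function $V_j-(\psi_j-\Lambda|\cdot-y_j|^2)^-$ has an interior minimum. At that point
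$$
\lambda(\psi_j-V_j)-C\Lambda\leq\nca_j[V_j]+o(1)\leq C.
$$
Hence $(V_j-\psi_j)(y_j)\geq-C'/\lambda-o(1)$, and the opposite bound is symmetric. So $V_j$ is eventually within $2C'/\lambda$ of a precompact sequence, for every $\lambda$.
\end{proof}

\subsection*{Uniform estimates}
Let $e(\delta)=\sqrt\delta+\sup\{\|f^A_{\delta'}-c(\cdot,A)\|_0:\delta'\leq\delta,\ |A|\leq\ve_0\}$. By Proposition \ref{eff}, $e(\delta)\to0$.

\begin{lemma}\label{rate}
$e(\delta)\leq C|\log\delta|^{-2}$.
\end{lemma}

\begin{proof}
Fix $q>(k+1)/\theta$. We claim that $\|f^A_{\delta'}-\overline{f^A_\delta}\|_0=o(e(\delta))$ as $\delta\to0$, uniformly for $\delta'\leq\delta^{2q+2}$ and $|A|\leq\ve_0$. Letting $\delta'\to0$, the claim also holds with $c$ in place of $f_{\delta'}$. Hence $e(\delta^{2q+2})=o(e(\delta))$, and the lemma follows by iteration.

Take any sequence of values of $\delta\to0$, $\delta'$, $A$ and fibers $Y$, omitting the index $j$. Work on the orbit of a maximum point of $w=u_{\delta'}-u_\delta$ on $Y$. After passing to a subsequence, Lemma \ref{hom} applies with $R=\delta^{-q}$, $s=e(\delta)$ and $U=u_\delta-c/\delta$.

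The function $h=(f_\delta-\bar f_\delta)/s$ satisfies $|h|\leq2$ and $\|h\|_1\leq C\delta^{-k-1}$. Moreover $\nabla h\to0$, by Lemma \ref{pen}, (ii) and \eqref{liou}. By \eqref{equi}, the function $\psi=-\int_0^RH_th\,dt$ satisfies $\bar L\psi=h-H_Rh=h+o(1)$ and $|\psi|\leq2R$. Put $V=(w(R\,\cdot)-w(0))/sR^2\leq0$, so that $\nca[V]=(f_{\delta'}-f_\delta)/s$.

For small $\kappa>0$, the function $V-(\kappa|\zeta|^2-R^{-2}\psi(R\,\cdot))^+$ has an interior maximum in $B_{1/2}$, at a point where $V\geq-1$. There $\nca[V]\leq C\kappa-h+o(1)$, that is,
$$
f_{\delta'}\leq\bar f_\delta+(C\kappa+o(1))s.
$$
At the same point, $f_{\delta'}\geq\max_Yf_{\delta'}-\delta'(sR^2+C/\delta)=\max_Yf_{\delta'}-o(s)$. This is the upper bound in the claim. The lower bound is symmetric.
\end{proof}

From now on $u_\delta$ means $u_\delta^0$, and $\delta$ is small.

\begin{lemma}\label{unif}
We have $C^{-1}I\leq g_\delta\leq CI$, and all leafwise derivatives of $g_\delta$ and $\nabla^2u_\delta$ are bounded independently of $\delta$. For $2\leq R\leq\delta^{-1/2}$ and on any orbit, $u_\delta$ is within $CR^2/\log R$ of an affine function on $B_R$.
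\end{lemma}

\begin{proof}
Write $u=u_\delta$. Let $u_R$ be its convolution at scale $R$ with a kernel in $C_c^\infty(B_1)$ which reproduces quadratic polynomials. Put
$$
E(R)=R^{-2}\sup_{x\in M}\ \inf_{\deg P\leq2}\ \sup_{B_R}|u(x\,\cdot)-P|, \qquad G(R)=\|\nabla^2u_R\|_0.
$$
Then $|u-u_R|\leq CE(R)R^2$ and $G(\vt R)\leq G(R)+C\vt^{-2}E(R)$ for $\vt<1$. The optimal $P$ has $|\nabla^2P|\leq G(R)+CE(R)$. If $G(R)\leq\ve_0$, Lemma \ref{pen}, (ii) with $\rho=u_R-CE(R)R^2$ gives
\begin{equation}\label{lap}
\Delta u\leq C(1+E(R)R^2).
\end{equation}
We claim that there are $\vt<1/4$ and $\Lambda$ such that
\begin{equation}\label{decay}
E(\vt R)\leq\tfrac12E(R)+\Lambda e(R^{-2}) \quad\mbox{if}\quad \Lambda\leq R\leq\delta^{-1/2},\quad E(R)+G(R)\leq1/\Lambda.
\end{equation}
If this fails for a given $\vt$, there is a sequence along which $R\to\infty$, $E(R)+G(R)\to0$ and $E(\vt R)>E(R)/2$. Since $E(\vt R)\leq\vt^{-2}E(R)$, also $e(R^{-2})=o(E(R))$, and so $E(R)R^2\to\infty$. Take $x$ realizing $E(\vt R)$ and $P$ optimal on $B_R$ at $x$. Put
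$$
A=P''\to0, \qquad s=E(R), \qquad U=u^A_{R^{-2}}-R^2c(x,A), \qquad V=\frac{(u-P-U)(R\,\cdot)}{sR^2}.
$$
Then $U=o(sR^2)$, and $\nca[V]=(f^0_\delta-f^A_{R^{-2}})/s$ is a constant plus $o(1)$. By \eqref{lap} and Lemma \ref{pen}, (ii), we can apply \eqref{liou} to $(u-P)/sR^2$ and to $U/sR^2$. So $\nabla V=o(R)$ on compact sets. By Lemma \ref{hom}, (ii), $V$ subconverges to a function bounded by $1$ whose image under $\bar L$ is constant. Its third derivatives on $B_{1/4}$ are bounded in terms of the ellipticity of $\bar a$. Thus $E(\vt R)\leq(C\vt+o(1))E(R)$, a contradiction for small $\vt$.

Let $R_i=\vt^i\delta^{-1/2}$. We have $E(R_0)+G(R_0)\leq Ce(\delta)$. Summing \eqref{decay} and using Lemma \ref{rate}, we obtain inductively
$$
G(R_i)+\sum_{l\leq i}E(R_l)\leq C\sum_{l\leq i}e(R_l^{-2})\leq C/\log R_i,
$$
as long as $R_i$ exceeds a fixed large number. This gives the last assertion. At the final scale, \eqref{lap} bounds $\Delta u$. The rest follows from \cite{TWWY} and the Schauder estimates.
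\end{proof}

\begin{proof}[Proof of Theorem \ref{CY}]
Let $Lv=\tr(g_\delta^{-1}v'')$, and let $|\cdot|_*$ be the supremum over all orbits of the $C^{1/2}(B_1)$ norm. We first show that for every $\ve>0$ and $v\in C^\infty(M)$,
\begin{equation}\label{linest}
|\nabla^2v|_*\leq C_\ve\delta^{-\ve}|(L-\delta)v|_*.
\end{equation}
Assume $|(L-\delta)v|_*=1$. Then $|\delta v|\leq1$ and $|Lv|\leq2$, so $|\delta v|_*\leq C$. Define $D(R)$ for $v$ as $E(R)$ was defined for $u$, but with affine functions. There is $C_0\geq2$ such that, for each $\vt<1/4$ and some $\Lambda=\Lambda(\vt)$,
\begin{equation}\label{growth}
D(\vt R)\leq C_0D(R)+\Lambda \qquad\mbox{if}\quad\Lambda\leq R\leq\delta^{-1/2}.
\end{equation}
Indeed, along a sequence of counterexamples, $R$ and $D(R)$ tend to infinity. For the optimal affine functions $\ell$, the functions $(v-\ell)(R\,\cdot)/D(R)R^2$ are locally equicontinuous by the Krylov-Safonov estimate. By Lemma \ref{unif}, we may apply Lemma \ref{hom}, (ii) with $s=0$ and $U$ equal to $u_\delta$ minus an affine function. The limit is $\bar L$-harmonic and bounded by $1$, so its Hessian is bounded on $B_{1/4}$. This is a contradiction if $C_0$ is large, independently of $\vt$.

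Now choose $\vt$ with $C_0\leq\vt^{-\ve}$ and iterate \eqref{growth} from $D(\delta^{-1/2})\leq1$. We get $D(2)\leq C\delta^{-\ve}$, and the Schauder estimate gives \eqref{linest}.

Let $X^I$ be a product of $|I|$ of the spanning adapted fields. Recall that $[X,\nabla^2]$ is a constant linear combination of components of $\nabla^2$. So $(L-\delta)X^Iu_\delta$ is a polynomial in $g_\delta^{-1}$, the derivatives of $\eta$ and the $\nabla^2X^{I'}u_\delta$ with $|I'|<|I|$. By induction and \eqref{linest}, $\|\nabla^2u_\delta\|_s\leq C\delta^{-\ve}$ for all $s$ and $\ve$. By \eqref{dioph}, the same bounds hold for $u_\delta-\bar u_\delta$.

The function $v=\partial_\delta u_\delta+\bar u_\delta/\delta$ solves $(L-\delta)v=u_\delta-\bar u_\delta$. The same induction therefore gives $\|\nabla^2\partial_\delta u_\delta\|_s\leq C\delta^{-\ve}$, which is integrable at $\delta=0$. By \eqref{dioph}, $u_\delta-\bar u_\delta$ converges in $C^\infty(M)$. Its limit satisfies $F_0[u]=c(\cdot,0)$.
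\end{proof}

\section{Chern-Ricci flow}\label{flow}

Let $M$ be admissible and let $\omega_0$ be any hermitian metric. The CRF exists as long as $\omega_0-tp(\omega_0)$ is positive modulo $\ddb C^\infty(M)$ \cite[Theorem 1.2]{TW2}. Since $\omega_0+t\alpha>0$, it exists for all $t\geq0$. We construct an approximate solution whose error is integrable in time.

Let $\eta$ be the matrix of $\omega_0$ along the orbits, and let $u$, $c$, $\eta_\infty$ be as in Theorem \ref{CY}. There is a unique smooth basic function $\psi$ such that $\omega_\infty:=\alpha+\ddb\psi$ is transversely positive and
\begin{equation}\label{KE}
\omega_\infty^m=e^{\psi-c}\alpha^m.
\end{equation}
This is the transverse Aubin-Yau theorem (cf.\ \cite{EK}, and \cite{ST} for the K\"ahler-Ricci flow analogue). Its usual proof applies. The a priori estimates are computations in $w$ combined with the maximum principle, and the linearization is an invertible elliptic operator on $\bca$.

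In the same way, $\Delta_\infty=\tr_{\omega_\infty}\ddb$ is an elliptic operator on $\bca$ of index zero. By the maximum principle, its kernel consists of the constants, and these are complementary to its image.

By \eqref{KE}, there is $h\in C^\infty(M)$ such that
$$
\log\frac{(t\omega_\infty+\omega_0+\ddb u)^n}{t^m\Omega}=\psi+\frac ht+O(t^{-2}).
$$
Take $v$ for this $h$ from Corollary \ref{lin}. Choose a basic function $\psi_1$ and a constant $b$ with $\Delta_\infty\psi_1+\la h\ra=b$. Put
\begin{gather*}
\chi=\omega_0+\ddb(u+\psi_1), \qquad \wt\phi=t\psi+u+\psi_1+b\log t+v/t,\\
\wt\omega=\omega_0+t\alpha+\ddb\wt\phi=t\omega_\infty+\chi+t^{-1}\ddb v.
\end{gather*}
Then $\wt\omega>0$ for $t\geq t_0$, with $t_0$ large. In $r:=\log(\wt\omega^n/t^m\Omega)-\partial_t\wt\phi$, the terms of order $1$ and $1/t$ cancel. So $t^2r$ is a smooth function of $(x,1/t)\in M\times[0,1/t_0]$. By (A4), the CRF-solution can be written for $t\geq t_0$ as
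\begin{equation}\label{MA}
\omega=\wt\omega+\ddb\vp, \qquad \dot\vp=\log\frac{\omega^n}{\wt\omega^n}+r.
\end{equation}

Fix finitely many charts (A3) whose subsets $\{|z|<1,|w|<1/2\}$ cover $M$. For $(z_0,w_0)$ in such a subset and $T$ large, we use the {\it stretched coordinates} and cylinders
$$
y=\big(z-z_0,\sqrt T(w-w_0)\big), \qquad Q_R=\{|y|<R\}\times(T-R^2,T].
$$
By \eqref{X}, $|\partial_w|_{\omega_0}\leq C(1+|z|)$. For $T/2\leq t\leq2T$, the matrix $\wt g$ of $\wt\omega(t)$ in these coordinates therefore has the following properties. It is uniformly equivalent to $I$ on $\{|y|<\sqrt T/4\}$. For bounded $z$, it is a smooth function of $(z,w,t/T,T^{-1/2})$ up to $T=\infty$. Finally, on $Q_R$ with $R=o(\sqrt T)$,
\begin{equation}\label{block}
\wt g=\begin{bmatrix}\chi_{z\bar z}&0\\0&(\omega_\infty)_{w\bar w}(w_0)\end{bmatrix}+o(1).
\end{equation}

\begin{proposition}\label{apriori}
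We have $C^{-1}\wt\omega\leq\omega\leq C\wt\omega$. After subtracting a constant from $\vp$, we have $|\vp|\leq Ct^{-\gamma_0}$ for some $\gamma_0\in(0,1)$, and all derivatives of $\vp$ in $(y,t)$ tend to zero on $Q_1$ as $T\to\infty$.
\end{proposition}

\begin{proof}
Since $r=O(t^{-2})$, the maximum principle gives $|\vp|\leq C$. Let $\square=\partial_t-\tr_\omega\ddb$. As $|\partial_t\wt\omega|_{\wt\omega}\leq C/t$, for $t_0$ large we have
$$
\square\vp=\dot\vp-n+\tr_\omega\wt\omega, \qquad |\square\dot\vp|\leq\tfrac12\tr_\omega\wt\omega+C.
$$
Hence $\square(\dot\vp-\vp)\leq C-\dot\vp$ and $\square(\dot\vp+\vp)\geq C^{-1}e^{-\dot\vp/n}+\dot\vp-C$. It follows that $|\dot\vp|\leq C$. In particular, $\tau=\tr_{\wt\omega}\omega$ and $\tr_\omega\wt\omega$ are bounded away from zero.

The metrics $\wt\omega$ have bounded geometry and $d\omega=d\wt\omega$. So the computation in \cite[Proposition 3.1]{TW2} gives
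$$
\square\log\tau\leq C\tau^{-2}|\partial\tau|_\omega(\tr_\omega\wt\omega)^{1/2}+C\tr_\omega\wt\omega.
$$
Following \cite{PS}, consider $\log\tau-\Lambda\vp+(\vp+C_1)^{-1}$, where $\vp+C_1\geq1$. At a maximum with $t>t_0$, we have $|\partial\tau|\leq(\Lambda+1)\tau|\partial\vp|$. The last summand contributes $-2|\partial\vp|^2_\omega(\vp+C_1)^{-3}$, which absorbs the gradient term. We are left with
$$
0\leq(C+C\Lambda^2\tau^{-2}-\Lambda)\tr_\omega\wt\omega+C\Lambda.
$$
For $\Lambda$ large, either $\tau\leq\Lambda$ or $\tr_\omega\wt\omega\leq C\Lambda$ at that point. In both cases $\tau$ is bounded there, and so $\omega$ and $\wt\omega$ are uniformly equivalent. The parabolic version of the estimate in \cite{TWWY}, proved in \cite[Section 5]{Chu}, and the Schauder estimates now bound all derivatives of $\vp$ on $Q_2$.

Write \eqref{MA} as $\lca_0\vp=r$, where $\lca_0f=\partial_tf-\int_0^1\tr_{\wt\omega+s\ddb\vp}(\ddb f)\,ds$. This operator is uniformly parabolic on $\{|y|<\sqrt T/4\}$. A bounded number of such balls, with half the radius, connect any two points of $M$. The Krylov-Safonov Harnack inequality thus gives $\max_Mf(3T/2)\leq C\min_Mf(2T)$ for nonnegative solutions of $\lca_0f=0$ on $M\times[T,2T]$. Apply it to the solutions with initial values $\vp(T)-\min\vp(T)$ and $\max\vp(T)-\vp(T)$. We obtain
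$$
\osc_M\vp(2T)\leq(1-1/C)\osc_M\vp(T)+C/T,
$$
so $\osc_M\vp\leq Ct^{-\gamma_0}$. After time $T$, the function $\vp$ stays within $C/T$ of the range of $\vp(T)$. Hence it converges to a constant at the same rate. The last claim follows by interpolation.
\end{proof}

\section{Convergence}\label{conv}

\begin{theorem}\label{main}
Let $M$ be admissible, for instance a quotient $\Gamma\backslash G$ satisfying \eqref{hyp}. Let $\omega(t)$ be the CRF-solution starting at any hermitian metric, and let $\omega_\infty$, $\chi$ be as in Section \ref{flow}.
\begin{itemize}
\item[(i)] There is $\gamma>0$ such that $\|\omega(t)-t\omega_\infty-\chi\|_s\leq C_st^{-\gamma}$ for all $s$ and $t\geq1$. In particular, $\omega(t)/t\to\omega_\infty$ smoothly.
\item[(ii)] $\omega_\infty=\alpha$ if and only if $c$ is constant. If $\omega_0$ is K\"ahler along the orbits, then $c=\log\det\bar\eta$.
\item[(iii)] $(M,\omega(t)/t)$ converges in the Gromov-Hausdorff sense to $\bca$, with the Riemannian metric defined by $|df|=|d(f\circ\pi)|_{\omega_\infty}$.
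\end{itemize}
\end{theorem}

\begin{remark}
For the K\"ahler-Ricci flow on fibrations with compact fibers, smooth convergence and asymptotic expansions are known in great generality (see \cite{HLT}).
\end{remark}

A derivative in $w$ costs a factor $\sqrt T$ in Proposition \ref{apriori}, and we have to recover it. We write $f=O^*(t^{-\nu})$ if the parabolic $C^{1/2}$ norm of $f$ on $Q_1$ is at most $CT^{-\nu}$, in all stretched coordinates.

\begin{lemma}\label{par}
Let $\lca=\partial_t-a^{i\bar j}\partial_i\partial_{\bar j}$ on $M$, with $a=(1+o(1))\wt g^{-1}$ and $a=O^*(1)$. If $|f|\leq Ct^{-\nu}$ and $\lca f=O^*(t^{-\nu-1})$, then for every $\nu'<\nu$,
$$
\partial_yf=O^*(t^{-\nu'-1/2}), \qquad \partial_y^2f=O^*(t^{-\nu'-1}).
$$
\end{lemma}

\begin{proof}
Let $D(R)=R^{-2}\inf_\ell\sup_{Q_R}|f-\ell|$, over affine functions $\ell(y)$. As in \eqref{growth}, we claim that for some $C_0\geq2$, every $\vt<1/4$ and some $\Lambda=\Lambda(\vt)$,
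$$
D(\vt R)\leq C_0D(R)+\Lambda T^{-\nu-1} \qquad\mbox{if}\quad\Lambda\leq R\leq\sqrt T/\Lambda.
$$
Along a sequence of counterexamples, $R\to\infty$, $R=o(\sqrt T)$ and $T^{-\nu-1}=o(D(R))$. We may assume that the centers converge. By the Krylov-Safonov estimate, the functions $(f-\ell)/D(R)R^2$, rescaled to $Q_1$, subconverge locally uniformly.

Let $P(y,t)$ be a quadratic polynomial in $y$ plus a linear function of $t$. Let $W$ be its complex Hessian in $z$, expressed in the coordinates $\zeta$ at the limit center. By Corollary \ref{lin}, there is $v_W\in C^\infty(M)$ with $\tr(\eta_\infty^{-1}(W+v_W''))=\tr(\la\eta_\infty^{-1}\ra W)$. By \eqref{block}, on $Q_R$ we have
$$
\lca\Big(R^2P\big(\tfrac yR,\tfrac{t-T}{R^2}\big)+v_W\Big)=\partial_tP-\tr(\la\eta_\infty^{-1}\ra W)-\omega_\infty^{\mu\bar\nu}P_{\mu\bar\nu}+o(1).
$$
Here Greek indices refer to the last $m$ coordinates, and the coefficients, being basic, are evaluated at the limit center. Since $v_W=o(R^2)$, the limit function is a viscosity solution of a uniformly parabolic equation with constant coefficients. Its interior estimates give a contradiction for $C_0$ large.

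Iterating with $\vt$ small gives $D(R)\leq CT^{-\nu'-1}$ for $2\leq R\leq\sqrt T/4$. The slopes of the optimal affine functions at consecutive scales differ by at most $CRD(R)$, so all of them are $O(T^{-\nu'-1/2})$. The Schauder estimate on $Q_2$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove by induction on $|I|$ that for every $\nu<\gamma_0$,
\begin{equation}\label{ind}
|X^I\vp|\leq Ct^{-\nu}, \qquad \partial_yX^I\vp=O^*(t^{-\nu-1/2}), \qquad \partial_y^2X^I\vp=O^*(t^{-\nu-1}).
\end{equation}
For $|I|=0$, apply Proposition \ref{apriori} and Lemma \ref{par} to $\lca_0\vp=r$.

By \eqref{X}, an adapted field is $\sqrt T$ times a bounded combination of the $\partial_y$. So the first bound in \eqref{ind} follows from the previous step of the induction. Also by \eqref{X}, $[X,\partial_y]$ is a combination of the $\partial_y$ whose coefficients are bounded and have $y$-derivatives $O(T^{-1/2})$. Hence $[X,\cdot]$ preserves the class of operators $b_2\partial_y^2+T^{-1/2}b_1\partial_y$, with $b_i$ smooth in $(z,w,T^{-1/2})$.

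Now apply $X^I$ to \eqref{MA}, and recall that $\log(\omega^n/\wt\omega^n)$ vanishes when $\ddb\vp=0$. We find that $\square X^I\vp-X^Ir$ is a sum of terms, each one an $O^*(1)$ factor times some $\partial_y^2X^{I'}\vp$ or $T^{-1/2}\partial_yX^{I'}\vp$ with $|I'|<|I|$. So $\square X^I\vp=O^*(t^{-\nu-1})$, and Lemma \ref{par} completes the induction. This proves (i), for any $\gamma<\gamma_0$.

Part (ii) follows from \eqref{KE} and Remark \ref{kahler}, since pluriharmonic functions on $M$ are constant.

By (i), the norm of $d(f\circ\pi)$ for $\omega(t)/t$ converges uniformly to $|df|$. So $\pi$ is $(1+o(1))$-Lipschitz, and paths in $\bca$ lift with their length multiplied by $1+o(1)$. By (A2), two points of a fiber are at distance at most $C(Rt^{-1/2}+R^{-\theta_0})$, for any $R\geq1$. This gives (iii).
\end{proof}

The flow preserves $d\omega$, and this form governs the curvature. Let $\mathcal R(t)$ be the supremum over $M$ of the norm of the Chern curvature tensor of $\omega(t)/t$, measured with $\omega(t)/t$. The symbol $\asymp$ means that the ratio stays between two positive constants for large $t$.

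\begin{theorem}\label{curv}
In the setting of Theorem \ref{main}, exactly one of the following occurs.
\begin{itemize}
\item[(i)] $\omega_0$ is not K\"ahler along the orbits. Then $\mathcal R(t)\asymp t$.
\item[(ii)] $\omega_0$ is K\"ahler along the orbits, but $d\omega_0(Z,JZ,X)$ is not basic for some $Z\in\kg$ and some adapted $X$. Then $\mathcal R(t)\asymp t^{1/2}$.
\item[(iii)] $\omega_0$ is K\"ahler along the orbits and all these functions are basic. Then $\mathcal R(t)$ is bounded for $t\geq1$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\ve=T^{-1/2}$. We use Latin indices $a,b,c$ for $z$ and Greek ones for $w$. By \eqref{ind}, the matrix of $\omega(T)$ in stretched coordinates is
$$
g=\begin{bmatrix}\chi_{a\bar b}&\ve\chi_{a\bar\nu}\\ \ve\chi_{\mu\bar b}&(\omega_\infty)_{\mu\bar\nu}\end{bmatrix}+O(\ve^2),
$$
where the error is estimated together with all its derivatives in $(z,w)$. A stretched derivative in $w$ is $\ve\partial_w$. We insert this into
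$$
R_{i\bar jk\bar l}=-\partial_i\partial_{\bar j}g_{k\bar l}+g^{p\bar q}\partial_ig_{k\bar q}\partial_{\bar j}g_{p\bar l},
$$
and note that $\mathcal R(T)=\ve^{-2}\sup|\Rm(\omega(T))|$.

The term of order $\ve^0$ is the Chern curvature of $\eta_\infty$ along the orbits. If it vanishes, then $\Delta\tr\eta_\infty\geq|\nabla\eta_\infty|^2/C$. Integrating over $M$ shows that $\eta_\infty$ is basic. By Remark \ref{kahler}, this proves (i).

In the other cases $\chi_{a\bar b}$ depends only on $w$. Modulo $O(\ve^2)$, the only curvature components are then $-\ve\partial_a\partial_{\bar b}\chi_{\mu\bar c}$ and their conjugates. They equal $-\ve\partial_{\bar b}\mathsf T_{a\mu\bar c}$, where $\mathsf T_{a\mu\bar c}=\partial_a\chi_{\mu\bar c}-\partial_\mu\chi_{a\bar c}$ is a component of $\partial\chi=\partial\omega_0$.

Modulo $\partial_z$, the field $\partial_w$ is a combination of adapted fields with coefficients depending only on $w$. Since $d\omega_0$ vanishes along the orbits, $\mathsf T$ is bounded in $z\in\CC^k$. By Liouville's theorem, $\partial_{\bar z}\mathsf T=0$ if and only if $\mathsf T$ is independent of $z$. By polarization, this is the condition in (iii).
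\end{proof}

\section{Chern-Ricci solitons}\label{sol}

We return to $M=\Gamma\backslash G$ satisfying \eqref{hyp}, and lift everything to $G$. A complete hermitian metric $\omega_+$ is an {\it expanding soliton} if $p(\omega_+)=-\omega_++\lca_V\omega_+$ for a complete holomorphic vector field $V$, where $\lca_V$ is the Lie derivative.

The charts in the proof of Proposition \ref{struct} make $G\to S$ a holomorphic affine bundle. Since $S$ is Stein, there is a holomorphic section through the identity, and we take it as $\{z=0\}$. Then $\Phi_t(z,w)=(\sqrt t\,z,w)$ is a biholomorphism of $G$ fixing the identity. Dilations of this kind were used in \cite{GTZ,AT}.

Let $\{e^a,e^\mu\}$ be a left-invariant $(1,0)$-coframe, with $e^a=d\zeta_a$ and $e^\mu=0$ along the orbits. By \eqref{X}, $e^a=(\Theta\,dz)^a+\ell^a(z,w)\cdot dw$, with $\ell^a$ real-affine in $z$. So $t^{-1/2}\Phi_t^*e^a$ converges locally smoothly to a form $e^a_+$, which is homogeneous of degree one in $z$.

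\begin{theorem}\label{soliton}
Let $\omega(t)$ be the CRF-solution starting at any hermitian metric $\omega_0$ on $M$.
\begin{itemize}
\item[(i)] $\Phi_t^*\omega(t)/t$ converges locally uniformly on $G$ if and only if $\omega_0$ is K\"ahler along the orbits. The limit is the expanding soliton
$$
\omega_+=\omega_\infty+i\sum\bar\eta_{a\bar b}\,e^a_+\wedge\overline{e^b_+}.
$$
\item[(ii)] The convergence is locally smooth if and only if $d\omega_0(X_1,X_2,X_3)$ is basic for all $X_1,X_2,X_3\in\ggo$.
\end{itemize}
\end{theorem}

\begin{remark}
The coframe $\{e^a_+,e^\mu\}$ satisfies the structure equations of $S\ltimes K$. If $\bar\eta$ is constant, then $\omega_+$ is left-invariant on this group, and for left-invariant $\omega_0$ we recover the limit found in \cite{LR}. In cases (i) and (ii) of Theorem \ref{curv}, no choice of diffeomorphisms and base points can give a smooth pointed hermitian limit, since the diameter of $M$ stays bounded and the curvature does not.
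\end{remark}

\begin{proof}
(i) By Theorem \ref{main}, the matrix of $\Phi_t^*\omega(t)/t$ in the coframe $\{t^{-1/2}\Phi_t^*e^a,e^\mu\}$ is $\operatorname{diag}(\eta_\infty\circ\Phi_t,\omega_\infty)+o(1)$. If it converges locally uniformly, then evaluating at $z/\sqrt t$ gives $\eta_\infty(z,w)=\eta_\infty(0,w)$. Conversely, it converges if $\eta_\infty$ is basic. Remark \ref{kahler} now gives the criterion and the formula for $\omega_+$.

The metric $\omega_+$ is complete: a path of finite length projects into a compact subset of $S$, and $|z|$ stays bounded along it by Gronwall's inequality. By \eqref{KE}, $\omega_+^n=e^\psi\Omega$. Hence $p(\omega_+)=-\omega_\infty=-\omega_++\lca_V\omega_+$, where $V$ generates $z\mapsto e^{s/2}z$.

(ii) Suppose that the convergence is smooth. Then $\Phi_t^*d\omega_0/t$ is locally bounded in $C^3$. Its coefficients in the above coframe are $t^{j/2-1}f\circ\Phi_t$, where $j\geq0$ and $f$ is a coefficient of $d\omega_0$. Differentiating three times in $z$ forces $\nabla^3f=0$. As $f$ is bounded, it is basic.

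Conversely, suppose that $d\omega_0$ has basic coefficients. Right translations preserve the volume and permute the fibers of $\pi$, so averaging the coefficients of a form commutes with $d$. Thus $\beta=\chi-\bar\chi$ is closed, where $\bar\chi$ is the averaged form. In particular $\omega_0$ is K\"ahler along the orbits, and $\beta|_{\kg\times\kg}=0$ by Remark \ref{kahler}.

Let $Z,Z'\in\kg^{1,0}$ and $W\in\ggo^{1,0}$. Since $\kg$ is an abelian ideal, the equation $d\beta(\overline{Z'},Z,\overline W)=0$ reads $\overline{Z'}\beta(Z,\overline W)=0$. So $\beta(Z,\overline W)$ is bounded and holomorphic on the orbits. It has average zero, hence it vanishes. For $Z\in\kg$ and $X_i\in\ggo$, we now get $0=d\beta(Z,X_1,X_2)=Z\beta(X_1,X_2)$. Therefore $\beta=0$.

It follows that $h$ is basic in Section \ref{flow}. We may then take $v=0$, and $r$ is basic. The metrics $T^{-1}\Phi_T^*\wt\omega(Tt)$ converge locally smoothly for $t\in[1/2,1]$. The potentials $T^{-1}\vp(\Phi_T\,\cdot,Tt)$ tend to zero and solve \eqref{MA} with respect to these metrics, with locally uniformly smooth data. Their Laplacians are bounded by Proposition \ref{apriori}. The interior estimates used in its proof give smooth convergence.
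\end{proof}

\section{Solvmanifolds and complex surfaces}\label{4dim}

\begin{example}
Let $G$ have a codimension one normal abelian subgroup and a lattice. By \cite[Lemma 6.1]{LR} and unimodularity, $\alpha$ is a nonnegative multiple of $e^1\wedge e^{2n}$ in the basis used there, and $\la e_2,\dots,e_{2n-1}\ra$ is an abelian ideal. If $\alpha=0$, every CRF-solution on $\Gamma\backslash G$ converges by \cite{Gll}. Otherwise \eqref{hyp} holds, and every normalized solution collapses to a circle. So the long-time behavior is known for all hermitian metrics on these manifolds.
\end{example}

\begin{example}
An Oeljeklaus-Toma manifold covered by $\HH^m\times\CC^k$ is a quotient $\Gamma\backslash G$ (see \cite{Ks,FV}). Here $\alpha$ is a positive multiple of the Poincar\'e form of $\HH^m$ and $\kg=\CC^k$ is an abelian ideal. Our results apply for all $m$ and $k$, and $\bca$ is an $m$-torus. If $k\geq2$, multiplying an invariant metric by a positive non-basic function gives case (i) of Theorem \ref{curv}.
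\end{example}

An Inoue surface is, up to a double cover, a quotient $\Gamma\backslash G$ satisfying \eqref{hyp} (see \cite{Hsg} and \cite[Section 7]{LR}), and $\bca$ is a circle. An elliptic bundle over a curve of genus at least two becomes principal on a finite unramified cover, so Example \ref{bundle} applies. Every non-K\"ahler minimal properly elliptic surface has such a bundle as a finite unramified cover (see \cite{TWY}). In all these cases $k=1$, and $\bar\eta$ is a positive function on the base $\bca$ of the cover.

\begin{corollary}\label{surf}
Let $M$ be any of these surfaces and let $\omega_0$ be a hermitian metric.
\begin{itemize}
\item[(i)] $\omega(t)/t$ converges in $C^\infty(M)$, at the rate $O(1/t)$.
\item[(ii)] The limit is $\alpha$ if and only if $\bar\eta$ is constant. This holds for every Gauduchon metric, and fails for some hermitian metric.
\item[(iii)] For an open and dense set of Gauduchon metrics, in the $C^\infty$ topology, the Chern curvature of $\omega(t)/t$ grows like $t^{1/2}$.
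\end{itemize}
\end{corollary}

\begin{proof}
Part (i) and the criterion in (ii) follow from Theorem \ref{main} on the cover. If $\omega_0$ is Gauduchon, then $\bar\eta$ is constant. For Inoue surfaces this is proved in \cite[Section 4]{AT}. For elliptic bundles it holds because the area of the fibers is a harmonic function on the base. Multiplying $\omega_0$ by a nonconstant positive basic function makes $\bar\eta$ nonconstant.

By the proof of Theorem \ref{curv}, the curvature grows like $t^{1/2}$ exactly when $\partial_{\bar z}\mathsf T_{zw\bar z}\not\equiv0$, which is an open condition. Suppose it fails for a Gauduchon metric $\omega_0$. Take a real function $f$, supported in a small chart, with $f_{z\bar z\bar z}\not\equiv0$. For small $\ve\ne0$,
$$
\omega_0+\ve\big(\bar\partial(f\,dw)+\partial(f\,d\bar w)\big)
$$
is a Gauduchon metric for which $\partial_{\bar z}\mathsf T_{zw\bar z}$ is a nonzero multiple of $f_{z\bar z\bar z}$.
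\end{proof}

\begin{remark}
Thus parts (1) and (3) of \cite[Conjecture 4.5]{TW3} are false. Part (2) is true for Gauduchon metrics, and it is true for all metrics once the limit is replaced by $\omega_\infty$ from \eqref{KE}. In \cite[Conjecture 4.2]{TW3}, the convergence statement is true and the curvature bound is false.
\end{remark}

\end{document}
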